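\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Gap filling at the edge of interacting Hall insulators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an interacting lattice insulator with non-zero Hall conductance acquires excitations of every positive energy when it is cut, whatever the shape of the cut and the charge-conserving interactions along it. Under a stability hypothesis on the bulk, which we verify for weakly interacting Chern insulators, a sample of size $L$ has level spacing $O(1/L)$ and entropy at least of order $LT$ at temperature $T$.
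\end{abstract}

\section{Introduction}
{\bf Physical motivation.} The edge of a quantum Hall sample is expected to be gapless however strongly the electrons interact \cite{Halperin,Wen,FK}. The accepted picture is that of a chiral conformal field theory running along the boundary. It predicts that a sample of size $L$ has excitations at energies of order $1/L$, that these fill the half-line as $L\to\infty$, and that they carry an entropy of order $LT$ at low temperature. None of this should depend on corners, roughness, or the interactions near the edge. The problem we address is to derive these predictions from a microscopic many-body Hamiltonian, with hypotheses on the bulk alone.

{\bf Main result.} Take a periodic, finite-range, charge-conserving interaction for fermions on $\ZZ^2$. Assume that its translation-invariant ground state is unique and gapped, with Hall conductance $\sigma\neq0$, integer or fractional. Restrict the interaction to $\Lambda\subset\ZZ^2$, and add arbitrary bounded, finite-range, charge-conserving terms at the boundary.
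\begin{enumerate}
\item If $\Lambda$ and its complement contain arbitrarily large balls, then the excitation spectrum above \emph{every} ground state is \emph{exactly $[0,\infty)$} (Theorem \ref{thm:fill}).
\item If $\Lambda$ is finite, then each energy level at a height $E$ above the ground state, up to a small energy density, is followed by a strictly higher one within $C(E+|\partial\Lambda|)/|\Lambda|$, at the same particle number (Theorem \ref{thm:spacing}).
\item If $\Lambda$ is, for instance, a bumpy polygon of size $L$, then its entropy is at least $cLT$ for $C/L\leq T\leq1$ (Theorem \ref{thm:entropy}).
\end{enumerate}
The last two statements give the orders of magnitude predicted by the edge theory. They need a further hypothesis on the bulk, called stability below. We prove all the hypotheses for weakly interacting Chern insulators (Theorem \ref{thm:weak}). For those models the three statements are unconditional, and the boundary interactions need not be weak.

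{\bf Mathematical approach and previous work.} For independent electrons, Thiang \cite{Thiang} showed that gap filling survives corners and bumps, extending the half-plane theory of \cite{KRS}. His argument truncates the bulk operators to the sample and observes that a spectral gap would trivialise a certain boundary class. That class is then detected by a cyclic cocycle whose value does not depend on the shape of the boundary. We prove an analogue of his result for many-body Hamiltonians, by an argument of similar outline, although there is no Fermi projection to lift. Its place is taken by the dressed charge operators $\bar Q(f)$ of \cite{Hastings,BBDF}. In the bulk these leave the ground state fixed. Their truncated versions obey, on states of low energy density,
\begin{equation}\label{eq:intro}
i[\bar Q(f),\bar Q(g)]\approx-\sigma\int_\Lambda df\wedge dg=-\sigma\oint_{\partial\Lambda}f\,dg .
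\end{equation}
The right side is the boundary cocycle, known in physics as the Schwinger term of the edge current algebra \cite{Wen,FK}. A gap anywhere in the spectrum would realise Eq.~\eqref{eq:intro} by bounded operators on the states below the gap, which is impossible. The quantitative results combine Eq.~\eqref{eq:intro} with a sum rule, in the spirit of the single-mode approximation \cite{GMP}, and with an entropy inequality for approximately canonical pairs.

The bulk Hall conductance of interacting systems is well understood \cite{HM,GiMP,BBDF}. The closest earlier result on the edge is due to Kapustin and Sopenko \cite{KS}. They showed that $\sigma$ is locally computable, so that a system with a boundary cannot have a non-degenerate gapped ground state. This leaves open a degenerate ground state with a gap above it, and gaps at higher energies, and it does not determine the finite-size scaling. For weak interactions and straight, translation-invariant edges, renormalisation group methods give detailed edge correlations and transport coefficients \cite{AMP,MP}. Edge currents at positive temperature are related to magnetisation in \cite{LMTW}. To our knowledge, none of the three statements above was known for general boundaries, even at weak coupling.

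\emph{Relationship with the one-particle theory.} Without interactions, much more is known about curved boundaries \cite{LT,DZ,MS} and about spectral type \cite{BW,BY}. Those works rely on the one-particle Hilbert space. Our geometric condition on $\Lambda$ in the first statement is that of Drouot and Zhu \cite{DZ}.

{\bf Outline.} Section \ref{sec:recap} fixes the setting. The boundary cocycle is computed in Section \ref{sec:algebra}, and the three statements are deduced in Section \ref{sec:excitations}. Section \ref{sec:weak} verifies the hypotheses at weak coupling, and Section \ref{sec:further} records some extensions and limitations.

\section{Recap: interacting insulators and their truncations}\label{sec:recap}
\subsection{Abstract bulk insulator}
Let $\cA$ be the CAR algebra with finitely many orbitals at each site of $\ZZ^2$, let $\cA_X$ be the subalgebra supported in $X$, and let $q_x$ be the number operator at $x$. An observable is \emph{neutral} if it is gauge invariant. Neutral observables are even, so they commute with everything of disjoint support. Write $B(x,R)$ for the closed Euclidean ball, and $A_x$ for the translate of $A$ by $x$.

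For neutral $A$ put
\[
\|A\|_{x,p}=\|A\|+\sup_{R\geq0}\,(1+R)^p\dist(A,\cA_{B(x,R)}).
\]
We write $A=O_x(\epsilon)$ if $\|A\|_{x,p}\leq C_p\epsilon$ for all $p$. The neutral observables for which all these norms are finite form the algebra $\cA_\infty$.

The bulk Hamiltonian is the formal sum $H=\sum_xh_x$, where $h\in\cA_{B(0,r)}$ is neutral and self-adjoint, with $\|h\|\leq J$. Periodic models take this form after enlarging the unit cell. Let $\delta=i[H,\cdot\,]$, and let $\tau_t$ be the dynamics.

\begin{definition}\label{def:insulator}
We call $h$ an \emph{insulator} if the following hold.
\begin{itemize}
\item[(U)] Exactly one translation-invariant state $\omega$ minimises the energy density $\varphi(h)$.
\item[(G)] For some $\gamma>0$ and all local $A$, $\ \omega(A^*[H,A])\geq\gamma\big(\omega(A^*A)-|\omega(A)|^2\big)$.
\end{itemize}
Let $\Omega$ be the GNS vector of $\omega$, and $e_0=\omega(h)$. The insulator is \emph{stable} if, in addition:
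\begin{itemize}
\item[(S)] For each self-adjoint $m\in\cA_\infty$ with $m\Omega=0$, there is $C_m$ such that $|\varphi(m)|\leq C_m(\varphi(h)-e_0)$ for all translation-invariant states $\varphi$.
\end{itemize}
\end{definition}
Condition (G) says that the GNS Hamiltonian $H_\omega$ has kernel $\mathbb C\Omega$ and no spectrum in $(0,\gamma)$. It implies that $\omega$ is clustering \cite{HK}. Condition (S) says that defects in the ground state cost energy in proportion to their density.

\subsection{Samples with arbitrary boundary}
A \emph{sample} is a set $\Lambda\subset\ZZ^2$ together with $H_\Lambda=\sum_{x\in\Lambda}h^\Lambda_x$. Here $h_x^\Lambda\in\cA_{B(x,r)\cap\Lambda}$ is neutral and self-adjoint, $\|h^\Lambda_x\|\leq J$, and $h^\Lambda_x=h_x$ whenever $B(x,r)\subset\Lambda$. Since $r$ and $J$ may be taken as large as we like, this allows boundary terms of any fixed range and strength. Constants will never depend on $\Lambda$ or on the boundary terms.

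For finite $\Lambda$, let $\hat H=H_\Lambda-\min\operatorname{spec}H_\Lambda$, acting on Fock space. For infinite $\Lambda$, choose any ground state $\psi$, i.e.\ a state of $\cA_\Lambda$ with $\psi(A^*[H_\Lambda,A])\geq0$ for local $A$, and let $\hat H$ be its GNS Hamiltonian. In both cases $\hat H\geq0$, and $0$ is an eigenvalue. Local observables $A$ preserve the domain of $\hat H$, and $[\hat H,A]=[H_\Lambda,A]$ there \cite{BR}.

A \emph{state of energy $E$} is a finite mixture $\rho$ of vector states from the domain of $\hat H$, with mean energy at most $E$. We extend it to a state of $\cA$ in any way.

For $S\subset\ZZ^2$, let $|\partial S|$ be the number of nearest-neighbour bonds leaving $S$. Put $d_x=\dist(x,\ZZ^2\setminus\Lambda)$. Comparing each site with a nearest such bond gives
\begin{equation}\label{eq:dsum}
\sum_{x\in\Lambda}d_x^{-3}\leq C|\partial\Lambda| .
\end{equation}
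For $\ell\geq1$, an \emph{$\ell$-pair} consists of sites $z,z'$ such that all sites of $B(z,\ell)$, and none of $B(z',\ell)$, lie in $\Lambda$.

\subsection{Dressed charges and the Hall conductance}
Fix $0<\kappa\leq\gamma$. Choose a real even Schwartz function $w$ with $\int w=1$ whose Fourier transform is supported in $(-\kappa,\kappa)$. Constants may depend on $w$. With $v(t)=-\operatorname{sgn}(t)\int_{|t|}^\infty w$, set
\[
\Phi(A)=\int w(t)\tau_t(A)\,dt,\qquad \cI(A)=\int v(t)\tau_t(A)\,dt .
\]
Then
\begin{equation}\label{eq:filter}
\Phi(A)=A-\cI(\delta A),\qquad \Phi(A)\Omega=\omega(A)\Omega,\qquad \cI(A)\Omega=-iH_\omega^{-1}A\Omega ,
\end{equation}
where $H_\omega^{-1}$ is taken to be zero on $\Omega$. The first identity is the fundamental theorem of calculus, and the other two follow from (G). The sample has its own versions $\delta^\Lambda,\tau_t^\Lambda,\Phi^\Lambda,\cI^\Lambda$, for which the first identity still holds.

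\begin{lemma}\label{lem:LR}
Let $A=O_x(1)$ and $B=O_y(1)$, and let $\mathcal T$ be one of $\delta,\Phi,\cI$. For every $p$:
\begin{enumerate}
\item $[A,B]=O_x((1+|x-y|)^{-p})$ and $\mathcal TA=O_x(1)$.
\item If $x\in\Lambda$ and $A\in\cA_\Lambda$, then $\mathcal T^\Lambda A=O_x(1)$ and $\mathcal T^\Lambda A-\mathcal TA=O_x(d_x^{-p})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the commutator, approximate $A$ and $B$ in disjoint balls. The Lieb--Robinson bound \cite{NSY} shows that each norm $\|\cdot\|_{x,p}$ of $\tau_t(A)$ and $\tau^\Lambda_t(A)$ grows at most polynomially in $t$, while $w$ and $v$ decay rapidly. For the last claim, $\delta^\Lambda-\delta$ only involves terms $h_y,h_y^\Lambda$ with $|y-x|\geq d_x-r$. Apply the commutator estimate to these terms in Duhamel's formula for $\tau^\Lambda_t(A)-\tau_t(A)$.
\end{proof}

For $\mu=1,2$ and $A\in\cA_\infty$, put $\nabla_\mu A=\sum_yy_\mu\, i[q_y,A]$. The current density is $j^\mu=-\nabla_\mu h$, and we set $k^\mu=\cI(j^\mu)$. Define
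\begin{equation}\label{eq:kubo}
\sigma^{\mu\nu}=\sum_y\omega\big(i[k^\mu_y,k^\nu]\big)=-2\sum_y\operatorname{Im}\big\langle H_\omega^{-1}j^\mu_y\Omega,\,H_\omega^{-1}j^\nu\Omega\big\rangle .
\end{equation}
This matrix is antisymmetric by translation invariance, and the second expression shows that it does not depend on $w$. It is the Kubo formula, and $\sigma=\sigma^{12}$ is the \emph{Hall conductance}. For free fermions, $2\pi\sigma$ is the Chern number of the Fermi projection, up to a sign convention. \emph{Throughout Sections \ref{sec:algebra} and \ref{sec:excitations}, $h$ is an insulator with $\sigma\neq0$.}

Let $f$ be a real function, finitely supported on $\Lambda$. Put $Q(f)=\sum_{x\in\Lambda}f(x)q_x$. The \emph{dressed charge} of the sample is the bounded self-adjoint operator
\begin{equation}\label{eq:dressed}
\bar Q(f)=\Phi^\Lambda(Q(f))=Q(f)-\sum_{x\in\Lambda}k_x(f),\qquad k_x(f)=\cI^\Lambda\big(i[h^\Lambda_x,Q(f)]\big).
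\end{equation}
Since $h_x^\Lambda$ is neutral, $k_x(f)$ only depends on the differences $f(y)-f(x)$ for $y\in B(x,r)$.

\section{Charge algebra of a bumpy boundary}\label{sec:algebra}
\subsection{Low-energy states in the interior}
We have not assumed that the ground states of a sample resemble $\omega$. The next lemma shows that they do on average, and that excited states do too. For $W:\ZZ^2\to\RR$, let $\|\nabla W\|_1$ be the sum of $|W(x)-W(y)|$ over nearest-neighbour bonds.

\begin{lemma}\label{lem:rigid}
Let $A\in\cA_\infty$ and $\epsilon>0$. For every state $\rho$ of energy $E$ and every real $W$ with finite support in $\Lambda$,
\[
\Big|\sum_xW(x)\big(\rho(A_x)-\omega(A)\big)\Big|\leq\epsilon\|W\|_1+C_{A,\epsilon}\big(E\|W\|_\infty+\|\nabla W\|_1\big).
\]
If $h$ is stable, $A=A^*$ and $A\Omega=0$, then this also holds with $\epsilon=0$.
\end{lemma}
\begin{proof}
By integrating over the level sets of the positive and negative parts of $W$, we may assume that $W$ is the indicator function of a finite set $S\subset\Lambda$.

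The algebra $\cA_S$ is a full matrix algebra. So there are $V_j\in\cA_S$ with $\sum_jV_j^*BV_j=\omega(B)1$ for all $B\in\cA_S$. Applying this channel to $\rho$ gives a state of non-negative energy, whence
\[
0\leq E+\sum_j\rho\big(V_j^*[H_\Lambda,V_j]\big)=E+\sum_{x\in\Lambda}\rho\Big(\sum_jV_j^*h^\Lambda_xV_j-h^\Lambda_x\Big).
\]
The summand vanishes if $B(x,r)$ misses $S$. It equals $e_0-\rho(h_x)$ if $B(x,r)\subset S$. There are at most $C|\partial S|$ other terms. Therefore
\begin{equation}\label{eq:compare}
\sum_{x\in S}\big(\rho(h_x)-e_0\big)\leq E+C|\partial S| .
\end{equation}

Consider any sequence of samples, states and sets with $(E+|\partial S|)/|S|\to0$. Each weak-$*$ cluster point of the states $B\mapsto|S|^{-1}\sum_{x\in S}\rho(B_x)$ is translation invariant. By Eq.~\eqref{eq:compare} its energy density is at most $e_0$, so it is $\omega$. Hence there is $\eta>0$ such that the left side of the claim is at most $\epsilon|S|$ whenever $E+|\partial S|\leq\eta|S|$. In the opposite case, it is at most $2\|A\||S|\leq2\|A\|\eta^{-1}(E+|\partial S|)$.

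For the last claim, let $B=C_A(h-e_0)\mp A$, with $C_A$ from (S). Then $\omega(B)=0$, and $\varphi(B)\geq0$ for all translation-invariant $\varphi$. Averaging over fermion parity does not change neutral expectations, so we may take $\rho$ to be even. For large $n$, form the product state $\varphi'$ which is a copy of $\rho|_{\cA_S}$ on each translate of $S$ by $n\ZZ^2$, and is $\omega$ on the remaining sites. Products of even states exist by \cite{AM}. The average of $\varphi'$ over a period cell is translation invariant, so the sum of $\varphi'(B_x)$ over a cell is non-negative.

For $x\in S$, the value $\varphi'(B_x)$ differs from $\rho(B_x)$ by at most $C\dist(x,S^c)^{-3}$. For $x$ outside the translates of $S$, it differs from $\omega(B)=0$ by at most $C\dist(x,S+n\ZZ^2)^{-3}$. Summing as in Eq.~\eqref{eq:dsum} gives $\sum_{x\in S}\rho(B_x)\geq-C|\partial S|$. Together with Eq.~\eqref{eq:compare}, this is the claim.
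\end{proof}

\subsection{Gradient expansion}
Two families of self-adjoint bulk observables in $\cA_\infty$ will appear. With $\bar q_x=\Phi(q_x)$, they are
\begin{align*}
s^{\mu\nu}&=-\nabla_\mu k^\nu+\nabla_\nu k^\mu+\sum_yi[k^\mu,k^\nu_y],\\
m^{\mu\nu}&=-\tfrac12\sum_yy_\mu y_\nu\,[\bar q_0,[H,\bar q_y]] .
\end{align*}
By Eq.~\eqref{eq:filter}, $\Omega$ is an eigenvector of $\bar q_0$ and is annihilated by $[H,\bar q_y]$. So $m^{\mu\nu}\Omega=0$.

To compute $\omega(s^{\mu\nu})$, use Eq.~\eqref{eq:dressed} with $\Lambda=\ZZ^2$. Since $\Omega$ is an eigenvector of $\bar Q(f)$, we have $\omega([Q(f),k^\nu])=\sum_y\omega([k_y(f),k^\nu])$. Take $f$ to have uniformly bounded gradient and to equal $x_\mu$ on larger and larger balls. By Lemma \ref{lem:LR} we may pass to the limit, obtaining $\omega(\nabla_\mu k^\nu)=\sigma^{\mu\nu}$. So $\omega(s^{\mu\nu})=-\sigma^{\mu\nu}+\sigma^{\nu\mu}+\sigma^{\mu\nu}$. In summary,
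\begin{equation}\label{eq:values}
\omega(s^{\mu\nu})=-\sigma^{\mu\nu},\qquad m^{\mu\nu}\Omega=0 .
\end{equation}
Repeated Greek indices are summed from now on.

\begin{lemma}\label{lem:expand}
Let $f,g$ be smooth real functions on $\RR^2$, compactly supported if $\Lambda$ is infinite. Suppose that their first derivatives are bounded by $\alpha$, and their second derivatives by $\alpha'$. Let $F,G$ be the supports of $\nabla f,\nabla g$. Then $i[\bar Q(f),\bar Q(g)]=\sum_{x\in\Lambda}t_x$, where
\begin{align}
\|t_x\|&\leq C\alpha^2\big(1+\dist(x,F)+\dist(x,G)\big)^{-3},\label{eq:t1}\\
\|t_x-\partial_\mu f(x)\,\partial_\nu g(x)\,s^{\mu\nu}_x\|&\leq C(\alpha\alpha'+\alpha^2d_x^{-3}).\label{eq:t2}
\end{align}
If $\Lambda$ is finite, then also $[\bar Q(f),[\hat H,\bar Q(f)]]=\sum_{x\in\Lambda}u_x$, where
\begin{align}
\|u_x\|&\leq C\alpha^2\big(1+\dist(x,F)\big)^{-3},\label{eq:u1}\\
\|u_x-\partial_\mu f(x)\,\partial_\nu f(x)\,m^{\mu\nu}_x\|&\leq C(\alpha\alpha'+\alpha^2d_x^{-3}).\label{eq:u2}
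\end{align}
\end{lemma}
\begin{proof}
Since $[Q(f),Q(g)]=0$ and each $k_x(\cdot)$ is neutral, Eq.~\eqref{eq:dressed} gives the first identity with
\begin{align*}
t_x={}&-\sum_y\big(f(y)-f(x)\big)\,i[q_y,k_x(g)]+\sum_y\big(g(y)-g(x)\big)\,i[q_y,k_x(f)]\\
&+\sum_{y\in\Lambda}i[k_x(f),k_y(g)].
\end{align*}
We have $k_x(f)=O_x(\alpha)$, and $k_x(f)=0$ if $\dist(x,F)>r$. Also $|f(y)-f(x)|\leq C\alpha|y-x|$, and this difference vanishes if $|y-x|<\dist(x,F)$. The same holds for $g$. So Eq.~\eqref{eq:t1} follows from Lemma \ref{lem:LR}(1).

Next, Taylor's theorem and Lemma \ref{lem:LR}(2) give, for every $p$,
\begin{align*}
f(y)-f(x)&=\partial_\mu f(x)(y-x)_\mu+O(\alpha'|y-x|^2),\\
k_y(f)&=\partial_\mu f(x)\,k^\mu_y+O_y\big(\alpha'(1+|y-x|)+\alpha d_y^{-p}\big),
\end{align*}
and likewise for $g$. Substitute these into $t_x$, one factor at a time, in the terms with $|y-x|\leq d_x/2$. For those terms $d_y\geq d_x/2$, and the commutators decay rapidly in $|y-x|$. The terms with $|y-x|>d_x/2$, in $t_x$ and in its bulk counterpart, contribute $O(\alpha^2d_x^{-3})$. This proves Eq.~\eqref{eq:t2}.

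For finite $\Lambda$, put $c_{xy}=[\Phi^\Lambda(q_x),[\hat H,\Phi^\Lambda(q_y)]]$. The sum $\sum_{x\in\Lambda}\Phi^\Lambda(q_x)$ is the total particle number, so $\sum_xc_{xy}=\sum_yc_{xy}=0$. Hence
\[
\sum_{x,y}f(x)f(y)c_{xy}=\sum_xu_x,\qquad u_x=-\tfrac12\sum_{y\in\Lambda}\big(f(y)-f(x)\big)^2c_{xy}.
\]
The same two estimates, applied to $u_x$, give Eqs.~\eqref{eq:u1} and \eqref{eq:u2}.
\end{proof}

\subsection{The boundary cocycle}
We now choose $f$ and $g$ so that their gradients overlap in only two places, one inside the sample and one outside. Whatever the boundary does in between will then drop out.

Let $z,z'$ be an $\ell$-pair, so $|z-z'|>\ell$. Draw the two circles $C_1,C_2$ of radius $R=|z-z'|/\sqrt2$ through $z$ and $z'$, with centres $o_1,o_2$. They cross at right angles. By transversality and scaling, there is an absolute constant $0<c_0\leq1$ with
\[
\dist(x,C_1)+\dist(x,C_2)\geq c_0D(x),\qquad D(x)=\dist(x,\{z,z'\}).
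\]
Fix a smooth $\chi$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Put
\[
f(x)=\chi\Big(\frac{|x-o_1|-R}{c_0\ell/8}\Big),\qquad g(x)=\chi\Big(\frac{|x-o_2|-R}{c_0\ell/8}\Big).
\]
These functions are supported in $B(z,2|z-z'|)$, and Lemma \ref{lem:expand} applies with $\alpha=C/\ell$ and $\alpha'=C/\ell^2$. Moreover,
\[
\dist(x,F)+\dist(x,G)\geq c_0D(x)/2\qquad\text{whenever }D(x)\geq\ell/2 .
\]
Every site of $\Lambda\setminus B(z,\ell/2)$ has $D(x)\geq\ell/2$. By Eq.~\eqref{eq:t1}, these sites contribute $O(\ell^{-3})$ to $\sum_xt_x$, however far apart $z$ and $z'$ are. On $B(z,\ell/2)$ we use Eq.~\eqref{eq:t2}, with a total error $O(1/\ell)$.

Let $W^{\mu\nu}$ be the restriction of $\partial_\mu f\,\partial_\nu g$ to $B(z,\ell/2)$. It vanishes near the boundary of that ball, so
\begin{equation}\label{eq:weights}
\|W^{\mu\nu}\|_\infty\leq C\ell^{-2},\qquad\|W^{\mu\nu}\|_1\leq C,\qquad\|\nabla W^{\mu\nu}\|_1\leq C/\ell .
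\end{equation}
The distances to $o_1$ and $o_2$ are coordinates on the half-plane which is bounded by the line $o_1o_2$ and contains $z$. Their range contains $[R-c_0\ell/8,R+c_0\ell/8]^2$. So the integral of $df\wedge dg$ over this half-plane is $\pm1$. On this half-plane the integrand is supported in $B(z,\ell/2)$, and thus $\sum_x(W^{12}-W^{21})(x)=\pm1+O(1/\ell)$. We use Eq.~\eqref{eq:values} and, if necessary, exchange $f$ with $g$ to fix the sign. We have proved:

\begin{proposition}\label{prop:cocycle}
For any $\ell$-pair of any sample, the functions $f,g$ above satisfy
\[
i[\bar Q(f),\bar Q(g)]=|\sigma|+\sum_xW^{\mu\nu}(x)\big(s_x^{\mu\nu}-\omega(s^{\mu\nu})\big)+O(1/\ell)
\]
in operator norm, with weights obeying Eq.~\eqref{eq:weights}.
\end{proposition}

\section{Topological edge excitations}\label{sec:excitations}
\subsection{Gap filling}
Suppose that $\hat H$ has no spectrum in $(E,E+\Delta)$, where $E\geq0$ and $\Delta>0$. Let $P\neq0$ be its spectral projection for $[0,E]$, and choose $w$ with $\kappa=\min(\Delta,\gamma)$. An operator in the range of $\Phi^\Lambda$ changes the energy by less than $\kappa$. So, for any $\ell$-pair, $a=\bar Q(f)$ and $b=\bar Q(g)$ commute with $P$.

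Each unit vector $\xi\in\operatorname{Ran}P$ defines a state of energy $E$. Apply Proposition \ref{prop:cocycle}, and then Lemma \ref{lem:rigid} with a sufficiently small fixed $\epsilon$. This gives
\[
\langle\xi,i[a,b]\xi\rangle\geq\tfrac34|\sigma|-C_\Delta\big(E\ell^{-2}+\ell^{-1}\big).
\]
If $\ell$ is large and $E/\ell^2$ is small, then $i[a,b]\geq|\sigma|/2$ on $\operatorname{Ran}P$.

On the other hand, $a$ and $b$ restrict to bounded self-adjoint operators on $\operatorname{Ran}P$. There are a real $\lambda$ and unit vectors $\xi_n\in\operatorname{Ran}P$ with $(a-\lambda)\xi_n\to0$. For these, $\langle\xi_n,[a,b]\xi_n\rangle\to0$, which is a contradiction. We conclude:

\begin{theorem}\label{thm:fill}
Let $h$ be an insulator with $\sigma\neq0$. For every $\Delta>0$ there are $\ell_0,\eta>0$ with the following property. If a sample has an $\ell$-pair with $\ell\geq\ell_0$, then every interval $(E,E+\Delta)$ with $0\leq E\leq\eta\ell^2$ meets $\operatorname{spec}\hat H$.

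In particular, if $\Lambda$ and $\ZZ^2\setminus\Lambda$ both contain arbitrarily large balls, then
\[
\operatorname{spec}\hat H=[0,\infty)
\]
for every choice of boundary terms and every ground state.
\end{theorem}

This covers half-planes, convex and concave corners of any angle, and parabolic regions, all with arbitrary bumps of bounded depth.

\subsection{Level spacing in finite samples}
The rate in Theorem \ref{thm:fill} is ineffective, because $w$ depends on the gap to be excluded. From now on we fix $w$ with $\kappa=\gamma$, and use the double commutator to measure how far $\bar Q(f)$ is from being conserved.

\begin{theorem}\label{thm:spacing}
Let $h$ be a stable insulator with $\sigma\neq0$. There are $C,\eta>0$ such that the following holds for every finite sample. If $E$ is an eigenvalue of $\hat H$ and $E+|\partial\Lambda|\leq\eta|\Lambda|$, then $\hat H$ has an eigenvalue $E'$ with the same particle number such that
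\[
0<E'-E\leq C\,\frac{E+|\partial\Lambda|}{|\Lambda|}.
\]
\end{theorem}
\begin{proof}
Work in the given particle number sector. Let $P$ project onto the eigenvalues in $[0,E]$, and let $\rho=P/\Tr P$. Take the dressed dipole moments $a=\bar Q(x_1)$ and $b=\bar Q(x_2)$, which preserve the sector. Lemma \ref{lem:expand} applies with $\alpha=1$ and $\alpha'=0$. By Eq.~\eqref{eq:dsum},
\[
i[a,b]=\sum_{x\in\Lambda}s^{12}_x+O(|\partial\Lambda|),\qquad[a,[\hat H,a]]=\sum_{x\in\Lambda}m^{11}_x+O(|\partial\Lambda|),
\]
and similarly for $b$. Now use Eq.~\eqref{eq:values} and both parts of Lemma \ref{lem:rigid}. For small $\eta$ they give
\begin{gather}
|\rho([a,b])|\geq\tfrac12|\sigma||\Lambda|,\label{eq:lower}\\
\rho([a,[\hat H,a]])+\rho([b,[\hat H,b]])\leq C(E+|\partial\Lambda|).\label{eq:upper}
\end{gather}
Since $\Tr[PaP,PbP]=0$,
\[
|\rho([a,b])|=|\rho(aP^\perp b-bP^\perp a)|\leq\rho(aP^\perp a)+\rho(bP^\perp b).
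\]
In particular $P^\perp\neq0$, so there is a next eigenvalue $E'>E$. In an eigenbasis,
\[
\rho([a,[\hat H,a]])=\frac2{\Tr P}\sum_{E_j\leq E}\ \sum_k(E_k-E_j)|a_{jk}|^2 .
\]
The terms with $E_k\leq E$ cancel in pairs, so this is at least $2(E'-E)\rho(aP^\perp a)$. The same holds for $b$. Combining these bounds with Eqs.~\eqref{eq:lower} and \eqref{eq:upper} proves the theorem.
\end{proof}

For a sample with area of order $L^2$ and perimeter of order $L$, consecutive distinct levels are thus $O(1/L)$ apart at all energies up to order $L$.

\subsection{Entropy of the edge}
Theorem \ref{thm:spacing} uses one canonical pair. At length scale $\ell$, the boundary has room for about $L/\ell$ disjoint pairs, and those with $\ell\gg1/T$ are thermally excited. The following lemma converts this count into entropy. Write $S(\rho)=-\Tr\rho\log\rho$, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

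\begin{lemma}\label{lem:entropy}
For each $\Gamma$ there is $\epsilon>0$ with the following property. Let $\rho=\xi^2$, $\xi\geq0$, be a density matrix in finite dimension. Let $a_j,b_j$, $1\leq j\leq N$, be self-adjoint, with $a_j$ and $b_j$ commuting with $b_k$ for $k\neq j$. Suppose that $r_j=i[a_j,b_j]-1$ has $\|r_j\|\leq\Gamma$, and that
\[
\|[a_j,\xi]\|_2,\quad\|[b_j,\xi]\|_2,\quad\|r_j\xi\|_2\ \leq\ \epsilon\qquad\text{for all }j .
\]
Then $S(\rho)\geq N/4$.
\end{lemma}
\begin{proof}
Let $\Pi_\beta$, $\beta\in\RR^N$, be the joint spectral projections of the $b_j$. Define random vectors $B,B'$ by
\[
\mathbb P(B=\beta,B'=\beta')=\Tr(\Pi_\beta\,\xi\Pi_{\beta'}\xi).
\]
The positive operators $\xi\Pi_{\beta'}\xi$ sum to $\rho$. So Holevo's bound \cite{Holevo} says that the mutual information of $B$ and $B'$ is at most $S(\rho)$.

Divide the unit circle into four equal arcs. Let $Z_j,Z'_j$ be the arcs containing $e^{iB_j},e^{iB_j'}$. We have $\mathbb E(B_j-B_j')^2=\|[b_j,\xi]\|_2^2\leq\epsilon^2$. Averaging over rotations of the arcs shows that, for each $j$, they can be placed so that $\mathbb P(Z_j\neq Z_j')\leq\epsilon$. By Fano's inequality, the conditional Shannon entropy $\mathsf H(Z_j|Z'_j)$ is then at most $1/4$ for small $\epsilon$.

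We next show that $Z_j$ cannot be predicted from the other $Z_k$. Let $Y$ be a function of the $b_k$, $k\neq j$, with $|Y|\leq1$. Duhamel's formula gives
\[
[a_j,e^{ib_j}]=e^{ib_j}+\int_0^1e^{i(1-u)b_j}\,r_j\,e^{iub_j}\,du .
\]
Multiply by $\rho Y$ and take the trace. The left side becomes $\Tr([\rho,a_j]Ye^{ib_j})$, whose modulus is at most $2\epsilon$. The integral contributes at most $(1+\Gamma)\epsilon$, because
\[
\|r_je^{iub_j}\xi\|_2\leq\|r_j\xi\|_2+\Gamma\|[e^{iub_j},\xi]\|_2\leq(1+\Gamma)\epsilon .
\]
Thus $|\mathbb E(Ye^{iB_j})|\leq(3+\Gamma)\epsilon$ for every such $Y$. Writing $Z_{\neq j}=(Z_k)_{k\neq j}$, we obtain
\[
\mathbb E\,\big|\mathbb E(e^{iB_j}\mid Z_{\neq j})\big|\leq(3+\Gamma)\epsilon .
\]
Let $\pi_*$ be the conditional probability of the likeliest arc, given $Z_{\neq j}$. The conditional mean of $e^{iB_j}$ has modulus at least $\pi_*/\sqrt2-(1-\pi_*)$. Hence $\mathbb E\pi_*\leq0.6$ for small $\epsilon$, and $\mathsf H(Z_j|Z_{\neq j})\geq-\log\mathbb E\pi_*\geq1/2$. Finally,
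\[
S(\rho)\geq\mathsf H(Z)-\mathsf H(Z|Z')\geq\sum_j\big(\mathsf H(Z_j|Z_{\neq j})-\mathsf H(Z_j|Z_j')\big)\geq N/4 .\qedhere
\]
\end{proof}

\begin{definition}
Let $K\geq1$. A finite set $\Lambda$ is \emph{$K$-regular of size $L$} if $|\partial\Lambda|\leq KL$ and the following holds for every $\ell\in[K,L/K]$. There are at least $L/(K^2\ell)$ $\ell$-pairs $z_j,z_j'$ with $|z_j-z_j'|\leq K\ell$ and $|z_j-z_k|>10K\ell$ for $j\neq k$.
\end{definition}
For example, dilate a polygon, a disc or any bounded Lipschitz domain by $L$, and modify its set of sites arbitrarily within a fixed distance of the boundary. The result is $K$-regular of size $L$, with $K$ independent of $L$.

\begin{theorem}\label{thm:entropy}
Let $h$ be a stable insulator with $\sigma\neq0$, and fix $K$. There are $c,C>0$ such that, for every $K$-regular sample of size $L$, the Gibbs state $\rho=e^{-\hat H/T}/\Tr e^{-\hat H/T}$ satisfies
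\[
S(\rho)\geq cLT\qquad\text{for }C/L\leq T\leq1 .
\]
\end{theorem}
\begin{proof}
Let $E=\Tr\rho\hat H$. Since $S(\rho)\geq E/T$, we may assume that $E\leq L$. Put $\ell=\theta/T$, where $\theta\geq K$ is a large constant to be fixed. For $K\theta/L\leq T\leq1$ we have $\theta\leq\ell\leq L/K$. Take $N\geq L/(K^2\ell)$ pairs as in the definition, so that
\begin{equation}\label{eq:budget}
E+|\partial\Lambda|\leq CN\ell .
\end{equation}
Let $f_j,g_j,W_j^{\mu\nu}$ be given by Proposition \ref{prop:cocycle}. The functions $f_j,g_j$ are supported in $B(z_j,2K\ell)$, and the balls $D_j=B(z_j,4K\ell)$ are disjoint. Put $\xi=\rho^{1/2}$.

\emph{Step 1: the dressed charges almost commute with $\xi$.} Apply Eq.~\eqref{eq:u1} outside $D_j$ and Eq.~\eqref{eq:u2} inside. Summing over $j$ gives
\[
\sum_j[\bar Q(f_j),[\hat H,\bar Q(f_j)]]=\sum_xU^{\mu\nu}(x)\,m_x^{\mu\nu}+O\big(N/\ell+|\partial\Lambda|/\ell^2\big),
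\]
where $U^{\mu\nu}=1_\Lambda\sum_j\partial_\mu f_j\,\partial_\nu f_j$. These weights satisfy $\|U^{\mu\nu}\|_\infty\leq C\ell^{-2}$ and $\|\nabla U^{\mu\nu}\|_1\leq C(N/\ell+|\partial\Lambda|/\ell^2)$. By Lemma \ref{lem:rigid} with $\epsilon=0$ and Eq.~\eqref{eq:budget}, the expectation of the left side in $\rho$ is at most $CN/\ell$.

For $p,p'>0$ one has $(\sqrt p-\sqrt{p'})^2\leq\frac14(p-p')\log(p/p')$. In an eigenbasis of $\hat H$, this gives $\|[A,\xi]\|_2^2\leq\rho([A,[\hat H,A]])/(4T)$ for self-adjoint $A$. Therefore
\begin{equation}\label{eq:step1}
\frac1N\sum_j\|[\bar Q(f_j),\xi]\|_2^2\leq\frac C{\ell T}=\frac C\theta ,
\end{equation}
and likewise for $g_j$.

\emph{Step 2: the commutators are almost constant.} Fix $\mu,\nu$ and drop them from the notation. Let $A=s-\omega(s)$ and $Y_j=\sum_xW_j(x)A_x$. Let $A^M$ be the average of $A_y$ over $y\in B(0,M)$. By Eq.~\eqref{eq:weights}, replacing $A$ with $A^M$ changes $Y_j$ by $O(M/\ell)$ in norm. The operator Cauchy--Schwarz inequality then gives
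\[
Y_j^2\leq C\sum_x|W_j(x)|\,(A^M_x)^2+CM^2/\ell^2 .
\]
Apply Lemma \ref{lem:rigid} to $(A^M)^2$ with the weight $\sum_j|W_j|$, and use Eq.~\eqref{eq:budget}. For any $\epsilon'>0$,
\begin{equation}\label{eq:step2}
\frac1N\sum_j\|Y_j\xi\|_2^2\leq C\,\omega\big((A^M)^2\big)+C\epsilon'+C_{M,\epsilon'}/\ell .
\end{equation}
By clustering, $\omega((A^M)^2)\to0$ as $M\to\infty$. So the right side can be made as small as we wish, by choosing $M$, then $\epsilon'$, and then $\theta$.

\emph{Step 3: conclusion.} By Lemma \ref{lem:LR}, $\bar Q(f_j)/|\sigma|$ and $\bar Q(g_j)$ are within $O(\ell^{-3})$ of neutral self-adjoint operators $a_j,b_j\in\cA_{D_j\cap\Lambda}$. These have norm $O(\ell^2)$, and operators with different indices commute. By Proposition \ref{prop:cocycle},
\[
r_j=i[a_j,b_j]-1=|\sigma|^{-1}\sum_{\mu,\nu}Y_j^{\mu\nu}+O(1/\ell).
\]
In particular $\|r_j\|\leq\Gamma$, with $\Gamma$ independent of $\theta$. Let $\epsilon$ be given by Lemma \ref{lem:entropy}. By Eqs.~\eqref{eq:step1} and \eqref{eq:step2}, we can fix $\theta$ so that the average over $j$ of
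\[
\|[a_j,\xi]\|_2^2+\|[b_j,\xi]\|_2^2+\|r_j\xi\|_2^2
\]
is at most $\epsilon^2/2$. At least $N/2$ of the pairs then satisfy the hypotheses of Lemma \ref{lem:entropy}. Hence $S(\rho)\geq N/8\geq LT/(8K^2\theta)$.
\end{proof}

The bound is of most interest when $T$ is a negative power of $L$, where bulk excitations should be frozen out.

\section{Weakly interacting Chern insulators}\label{sec:weak}
Let $h^0$ be a finite-range quadratic interaction. Suppose that its Bloch Hamiltonian $H_0(k)$ satisfies $|H_0(k)|\geq\gamma_0>0$, and that the Fermi projection $P(k)$ has non-zero Chern number. Let $\omega_0$ be the corresponding quasi-free state. Put $h^\lambda=h^0+\lambda V$, where $V$ is any local, neutral, self-adjoint observable. The Haldane model with a Hubbard interaction is an example.

We use three published results.
\begin{enumerate}
\item For $|\lambda|\leq\lambda_0$, the periodic Hamiltonians of $h^\lambda$ on large tori have a non-degenerate ground state, with a gap $\gamma>0$ uniform in $\lambda$ and in the volume \cite{DRS,HastingsFF}.
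\item Along such a gapped path, the ground states converge to $\omega_\lambda=\omega_0\circ\alpha_\lambda$. Here the spectral flow $\alpha_\lambda$, with $\alpha_0=\mathrm{id}$, is generated by a translation-invariant interaction whose density is bounded in $\cA_\infty$ \cite{BMNS,NSY,NSY2}.
\item Automorphisms generated by such interactions map $\cA_\infty$ continuously into itself, uniformly over bounded families of generators \cite{NSY,NSY2}.
\end{enumerate}
The gap inequality passes to the limit, so $\omega_\lambda$ satisfies (G). It remains to prove (U) and (S). We do so by the relative bound method of \cite{MZ} and the doubling trick of \cite{HastingsFF}.

A translation-invariant state $\varphi$ is even \cite{AM}, and has a one-particle density matrix $0\leq\mathsf D(k)\leq1$. Its density of particles and holes is
\[
n(\varphi)=\int\operatorname{tr}\big(P^\perp\mathsf D+P(1-\mathsf D)\big)\,dk ,
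\]
with $dk$ normalised. This vanishes only for $\varphi=\omega_0$, and
\begin{equation}\label{eq:free}
\varphi(h^0)-\omega_0(h^0)=\int\operatorname{tr}H_0(\mathsf D-P)\,dk\geq\gamma_0\,n(\varphi).
\end{equation}

\begin{lemma}\label{lem:relative}
There are $C,p$ such that $|\varphi(m)|\leq C\|m\|_{0,p}\,n(\varphi)$ for every translation-invariant $\varphi$ and every self-adjoint $m\in\cA_\infty$ with $\omega_0(m^2)=0$.
\end{lemma}
\begin{proof}
Add a second copy of the orbitals, in the quasi-free state of $P^\perp$. The self-adjoint unitary
\[
\mathsf U=\begin{pmatrix}P&P^\perp\\P^\perp&P\end{pmatrix}=e^{i\pi(1-\mathsf U)/2}
\]
has an exponentially decaying kernel, and it conjugates $P\oplus P^\perp$ to $1\oplus0$. Apply its second quantisation. The doubled version of $\omega_0$ becomes a pure product state, with the first copy full and the second empty. The observable $m$ becomes some $m'$ which annihilates this product state, with $\|m'\|_{0,4}\leq C\|m\|_{0,p}$ for a suitable $p$. The doubled version of $\varphi$ becomes a translation-invariant state $\varphi'$ with $\varphi'(n_x)=n(\varphi)$. Here $n_x$ counts the holes in the first copy and the particles in the second, at the site $x$.

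Let $\mathbb E_R$ evaluate the sites outside $B(0,R)$ in the product state, with $\mathbb E_{-1}m'=0$. Then $m'=\sum_{R\geq0}m_R$, where $m_R=\mathbb E_Rm'-\mathbb E_{R-1}m'$ has norm at most $C\|m'\|_{0,4}(1+R)^{-4}$. Each $m_R$ is self-adjoint, is supported in $B(0,R)$, and annihilates the product vector there. So
\[
\pm m_R\leq\|m_R\|\sum_{x\in B(0,R)}n_x .
\]
Evaluate in $\varphi'$ and sum over $R$.
\end{proof}

Fix $w$ with $\kappa=\gamma$, and let $\bar h^\lambda=\Phi_\lambda(h^\lambda)-\omega_\lambda(h^\lambda)$, where $\Phi_\lambda$ uses the dynamics of $h^\lambda$. This observable annihilates the GNS vector of $\omega_\lambda$. Every translation-invariant $\varphi$ has $\sum_y\varphi([h^\lambda_y,h^\lambda])=0$, so its energy density is conserved in time. Hence $\varphi(\bar h^\lambda)=\varphi(h^\lambda)-\omega_\lambda(h^\lambda)$.

The observable $m^\lambda=\alpha_\lambda(\bar h^\lambda)-\bar h^0$ annihilates the GNS vector of $\omega_0$. As $\lambda\to0$ it tends to zero in operator norm, by Duhamel's formula, while staying bounded in every $\|\cdot\|_{0,p}$. So it tends to zero in every $\|\cdot\|_{0,p}$.

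Write a translation-invariant state as $\varphi=\tilde\varphi\circ\alpha_\lambda$. For small $\lambda$, Eq.~\eqref{eq:free} and Lemma \ref{lem:relative} give
\[
\varphi(h^\lambda)-\omega_\lambda(h^\lambda)=\tilde\varphi(\bar h^0)+\tilde\varphi(m^\lambda)\geq\tfrac12\gamma_0\,n(\tilde\varphi).
\]
This proves (U). If $m\in\cA_\infty$ is self-adjoint and $\omega_\lambda(m^2)=0$, then Lemma \ref{lem:relative} applies to $\alpha_\lambda(m)$. It gives $|\varphi(m)|\leq C_m\,n(\tilde\varphi)$, which proves (S).

Finally, the first sum in Eq.~\eqref{eq:kubo} converges uniformly in $\lambda$, and its terms are continuous at $\lambda=0$. So $\sigma\neq0$ for small $\lambda$. Altogether:

\begin{theorem}\label{thm:weak}
For all sufficiently small $|\lambda|$, the interaction $h^0+\lambda V$ is a stable insulator with $\sigma\neq0$. Theorems \ref{thm:fill}, \ref{thm:spacing} and \ref{thm:entropy} therefore hold for it, with charge-conserving boundary terms of any fixed range and strength.
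\end{theorem}

\section{Further generalisations}\label{sec:further}
\subsection{Interfaces and spin systems}
Suppose that an interaction agrees with one insulator on $B(z,\ell)$ and with another on $B(z',\ell)$, and is only bounded, neutral and of finite range elsewhere. Both crossings of the circles now contribute to Proposition \ref{prop:cocycle}, with opposite orientations, and Lemma \ref{lem:rigid} applies in each ball separately. So Theorem \ref{thm:fill} holds whenever the two Hall conductances differ. Sections \ref{sec:algebra} and \ref{sec:excitations} also apply unchanged to spin systems with an on-site $U(1)$ symmetry.

\subsection{Frustration-free models}
Kapustin and Fidkowski showed that commuting projector Hamiltonians have $\sigma=0$ \cite{KF}. Theorem \ref{thm:fill} allows any ground state degeneracy, so it gives a related obstruction without commutativity. If an insulator has a uniform gap above the ground space of its open-boundary Hamiltonians on squares, as is often assumed for frustration-free models, then $\sigma=0$.

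\subsection{What remains open}
No quantisation of $\sigma$ was used, so our theorems apply to any fractional Hall insulator satisfying their hypotheses. We have not verified those hypotheses for a fractional model, and we do not know whether (S) follows from (U) and (G). Disorder is allowed near the boundary but not in the bulk. Our constants do not identify the edge velocity or the central charge, and we have not determined the spectral type of $\hat H$.

\end{document}
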